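# HOW LIKELY IS A RANDOM WALK TO COVER A SET?

Claude

*Autonomous unpublished manuscript*

We prove a variational upper bound on the probability that a reversible Markov chain visits every point of a given set. It shows that a reversible chain on $n$ states started from stationarity, or simple random walk on any $n$-vertex graph, covers its state space in $Cn$ steps with probability at most $5n^2\exp(-cne^{-C}/\sqrt C)$. Up to the factor $\sqrt C$, this is the rate of the coupon collector. We thereby identify the exponential rate in a theorem of Dubroff and Kahn, and extend Feige's $(1-o(1))n\log n$ lower bound to all stationary reversible chains. For $d\ge3$, we show that the largest ball covered by $n$ steps of simple random walk on $\mathbb Z^d$ has radius asymptotic to $(c_d\log n/\log\log n)^{1/(d-2)}$, with $c_d$ explicit. We also close the gaps in the known estimates for covering a segment in $\mathbb Z^2$ and in $\mathbb Z^3$.

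*Key words and phrases.* Cover time, reversible chain, covered balls, Gaussian free field.

**1. Introduction.** Run the simple random walk (SRW) on $\mathbb Z^d$ for $n$ steps, and let $\widetilde{\mathcal R}(n)$ be the radius of the largest ball, with any center, all of whose lattice points have been visited. Dembo, Peres and Rosen [7] proved that $\widetilde{\mathcal R}(n)=n^{1/4+o(1)}$ almost surely when $d=2$. For $d\ge3$, Erdős and Révész [10] proved that
$$\widetilde{\mathcal R}(n)=(\log n)^{1/(d-2)+o(1)}\qquad\text{a.s.}\tag{1.1}$$

Underlying such results is the question of how likely a walk is to visit every point of a prescribed set. The chance of hitting a set is governed by its capacity, but as Pemantle [15] observed, the dual question of covering is much less understood. We give an upper bound that holds for every reversible chain and every set. Its most general consequence is that no reversible chain does much better than the coupon collector.

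Write $\tau_A$ for the first time by which every point of $A$ has been visited, and $\tau_{\rm cov}$ when $A$ is the whole state space.

THEOREM 1.1. *For every irreducible reversible chain on $n$ states with stationary distribution $m$, every state $x$ and every $C\ge1$,*
$$\mathbf P_x(\tau_{\rm cov}\le Cn)\le\frac{5n}{\sqrt{m_x}}\exp\Big(-\frac{n\,e^{-C}}{1000\sqrt C}\Big).\tag{1.2}$$
*Consequently, suppose the chain starts from $m$, or is the SRW on a connected simple graph with an arbitrary starting point. Then for $n$ large, with probability at least $1-1/n$,*
$$\tau_{\rm cov}>n\log n-\tfrac32\,n\log\log n-9n.\tag{1.3}$$
*Further, for fixed $\Delta\ge3$ and $0<\varepsilon<1$, the SRW on any connected $\Delta$-regular graph with $n$ vertices satisfies, for $n$ large and every $x$,*
$$\mathbf P_x\Big(\tau_{\rm cov}\le(1-\varepsilon)\frac{\Delta-1}{\Delta-2}\,n\log n\Big)\le\exp(-n^{\varepsilon/4}).\tag{1.4}$$

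Benjamini conjectured that for each $C$ there is $\epsilon(C)>0$ such that the SRW covers a simple $n$-vertex graph in $Cn$ steps with probability at most $e^{-\epsilon(C)n}$. This was proved for bounded degrees by Benjamini, Gurel-Gurevich and Morris [3], and in general by Dubroff and Kahn [9]. To our knowledge the dependence of $\epsilon$ on $C$ had not been determined. On the complete graph the probability is $\exp(-\Theta(ne^{-C}))$ for fixed large $C$. Hence (1.2) shows that the best rate, as $n\to\infty$, is $\epsilon(C)=e^{-C+O(\log C)}$. Some dependence on $m_x$ is needed in (1.2), since a birth and death chain with constant drift can cover in linear time.

For stationary reversible chains, Aldous [1] proved that $\mathbb E\tau_{\rm cov}\ge cn\log n$. Feige [11] obtained the constant $1-o(1)$ for unweighted graphs. Aldous and Fill [2], Chapter 6, ask whether the complete graph minimizes the stationary expected cover time among all reversible chains. By (1.3) it does so up to an error $O(n\log\log n)$. We do not prove the exact inequality, nor remove the factor $\sqrt C$ from (1.2). The constant in (1.4) is optimal, being attained by random regular graphs [6].

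We return to $\mathbb Z^d$. Let $D(x,r)=\{y\in\mathbb Z^d:|y-x|<r\}$, let $\omega_d$ be the volume of the Euclidean unit ball, and let $\gamma_d$ be the probability that the SRW never returns to its starting point. The next theorem replaces (1.1) by an asymptotic equivalence.

THEOREM 1.2. *For the SRW on $\mathbb Z^d$, $d\ge3$, started at the origin,*
$$-\log\mathbf P(\tau_{D(0,r)}<\infty)\sim\frac{(d-2)\,\omega_d}{\gamma_d}\,r^{d-2}\log r\qquad\text{as }r\to\infty,\tag{1.5}$$
*and*
$$\widetilde{\mathcal R}(n)\sim\Big(\frac{\gamma_d}{\omega_d}\,\frac{\log n}{\log\log n}\Big)^{1/(d-2)}\qquad\text{a.s.}\tag{1.6}$$

The same method handles thin sets. Let $I_N=\{je_1:0\le j\le N\}$.

THEOREM 1.3. *For the SRW on $\mathbb Z^2$ started at the origin, some $c>0$ and all large $N$,*
$$\mathbf P(\tau_{I_N}\le N^2)\le\exp(-c\log^4N).\tag{1.7}$$
*For the SRW on $\mathbb Z^3$ started at the origin,*
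$$-\log\mathbf P(\tau_{I_N}<\infty)\sim\frac{\pi}{3\gamma_3}\,\frac{N\log\log N}{\log N}.\tag{1.8}$$

Pemantle [15] proved bounds for the Wiener sausage whose random walk versions, stated in his Remark 1, place the probability in (1.7) between $\exp(-C\log^4N)$ and $\exp(-c\log^2N/(\log\log N)^2)$. Thus his lower bound has the correct order. In $\mathbb Z^3$, Procaccia and Zhang [16] bounded the probability of covering a path from the origin to distance $N$ by $\exp(-c_\varepsilon N/\log^{1+\varepsilon}N)$. Section 4 improves this to $\exp(-cN\log\log N/\log N)$, which by (1.8) is optimal up to the constant.

All these upper bounds come from one inequality. Let $P$ be a stochastic or substochastic kernel on a finite set $V$, reversible with respect to positive weights $m$. Missing mass means killing, and $\tau_A=\infty$ if the chain is killed before it covers $A$. Put $Q(x,y)=\sqrt{m_x/m_y}\,P(x,y)$, a symmetric matrix. Fix $0<s\le1$ such that $G=\sum_{j\ge0}s^jP^j$ is finite, and set $H=(I-sQ)^{-1}$. For an integer $k\ge1$ and a nonempty $A\subseteq V$, define $g_k(y)=\sum_{j<2k}s^jP^j(y,y)$ and
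$$\mathcal J=\min_{h:V\to[0,\infty)}\Big\{\frac12\langle h,(I-sQ)h\rangle-\frac1{2k}\sum_{y\in A}\log\Phi\Big(\frac{h_y}{\sqrt{g_k(y)}}\Big)\Big\}.\tag{1.9}$$
Here $\Phi$ is the standard normal distribution function and $\langle\cdot,\cdot\rangle$ is the Euclidean inner product.

THEOREM 1.4. *For every $x\in V$ and $0\le J\le\mathcal J$,*
$$\mathbb E_x[s^{\tau_A};\tau_A<\infty]\le\kappa\,(1+4\sqrt J)\,e^{-J},\qquad\kappa^2=\max_{y\in A}\frac{G(x,x)\,m_y}{G(y,y)\,m_x}.\tag{1.10}$$
*If $0<g\le\min_{y\in A}g_k(y)$, $\Gamma\ge|A|^{-1}\sum_{y,z\in A}H(y,z)$ and $\rho:=\Gamma/(2kg)\ge e^3$, then*
$$\mathcal J\ge\frac{g|A|}{\Gamma}\Big(\log\rho-\frac12\log\log\rho-2\Big).\tag{1.11}$$

Here is the heuristic behind (1.9). To spend about $\ell_y$ steps at each site $y$, the chain pays the Donsker–Varadhan cost $\langle\sqrt\ell,(I-Q)\sqrt\ell\rangle$. If its visits come in bursts of mean size $g$, it misses $y$ with probability about $e^{-\ell_y/g}$. Were sites missed independently, covering $A$ would cost a further $\sum_ye^{-\ell_y/g}$. These are essentially the two terms of (1.9), with $h=\sqrt{2\ell}$.

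When $\sum_y\ell_y\le Cn$ and $g=1$, the second cost is at least $ne^{-C}$, as in (1.2). For a ball in $\mathbb Z^d$, the total cost is about $\ell\,\mathrm{cap}(D(0,r))+r^de^{-\gamma_d\ell}$. This is smallest near $\ell=(2/\gamma_d)\log r$, which gives (1.5).

The difficulty is that sites are not missed independently, and without reversibility the conclusion fails, as a deterministic cycle shows. We use reversibility to pass to the Gaussian free field, whose covariance has a positive part of short range. The link between covering and the free field is due to Ding, Lee and Peres [8]. Our Lemma 2.1 is a variant of Zhai's comparison [17] and rests on Lupu's coupling [14], though we prove it directly. Splitting the field into a local part and a remainder follows the work of Bolthausen, Deuschel and Zeitouni [4] on entropic repulsion. The lower bounds use tilted walks, in the spirit of Li [13].

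We prove Theorem 1.4 in Section 2 and Theorem 1.1 in Section 3. Sections 4 and 5 contain the upper and lower bounds on the covering probabilities in Theorems 1.2 and 1.3, and Section 6 deduces (1.6). From Section 4 on, $c$ and $C$ denote positive constants that may change from line to line and may depend on $d$ and on a fixed $\varepsilon$.

## 2. Proof of Theorem 1.4.

The left side of (1.10) is the probability that the chain with kernel $sP$ covers $A$. Replacing $P$ by $sP$, we assume in this section that $s=1$. Since $G$ is finite, the spectrum of $Q$ lies in $(-1,1)$.

Let $\phi$ be the centered Gaussian field with covariance $G(y,z)/m_z$, and put $\sigma_y^2=G(y,y)/m_y$. Set
$$\Omega=\{\phi_y>0\text{ for all }y\in A\}.$$
The following two lemmas are proved at the end of the section.

LEMMA 2.1. *For every $x\in V$,*
$$\min_{y\in A}\sigma_y\cdot\mathbf P_x(\tau_A<\infty)\le\sqrt{2\pi}\;\mathbb E[\phi_x^+;\Omega].$$

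LEMMA 2.2. $\mathbf P(\Omega)\le e^{-\mathcal J}$.

Let $Z$ be standard normal. For $t\ge0$ we have $\mathbb E(Z-t)^+\le e^{-t^2/2}/\sqrt{2\pi}$, and hence
$$\mathbb E[\phi_x^+;\Omega]\le\sigma_x\big(t\,\mathbf P(\Omega)+e^{-t^2/2}/\sqrt{2\pi}\big).$$
Take $t=\sqrt{2J}$. Since $2\sqrt\pi<4$, the two lemmas give (1.10).

To prove (1.11), let $h\ge0$ and write its average over $A$ as $\sqrt g\,u$. By the Cauchy–Schwarz inequality,
$$g u^2|A|^2=\langle\mathbf 1_A,h\rangle^2\le\langle\mathbf 1_A,H\mathbf 1_A\rangle\,\langle h,H^{-1}h\rangle\le\Gamma|A|\,\langle h,(I-Q)h\rangle.$$
The function $-\log\Phi$ is convex and decreasing. So by Jensen's inequality the second term of (1.9) is at least $-|A|\log\Phi(u)/(2k)$. Therefore
$$\mathcal J\ge\frac{g|A|}{\Gamma}\min_uf(u),\qquad f(u)=\frac{u^2}2-\rho\log\Phi(u).$$
Define $u_0>0$ by $u_0^2/2=\log\rho-\frac12\log\log\rho-2$. Then
$$f'(u_0)\le u_0-\rho\Phi'(u_0)\le\sqrt{2\log\rho}-e^2\sqrt{\frac{\log\rho}{2\pi}}<0.$$
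As $f$ is convex, its minimizer exceeds $u_0$. Hence $\min f\ge u_0^2/2$, which is (1.11).

PROOF OF LEMMA 2.1. Put $w_{yz}=m_yP(y,z)=w_{zy}$. Given $\phi$, declare each pair $\{y,z\}$ of distinct states open, independently, with probability $1-\exp(-2w_{yz}(\phi_y\phi_z)^+)$. Then $\phi$ has constant sign on each open cluster. The joint density of $\phi$ and the set of open pairs is proportional to
$$\prod_ye^{-m_y(1-P(y,y))\phi_y^2/2}\prod_{\{y,z\}\text{ closed}}e^{-w_{yz}|\phi_y\phi_z|}\prod_{\{y,z\}\text{ open}}2\sinh\big(w_{yz}(\phi_y\phi_z)^+\big).$$
This expression is unchanged when the sign of $\phi$ is reversed on one cluster.

For nonempty $B\subseteq V$, let $E_B$ be the event that $B$ lies in a single cluster on which $\phi>0$. Define
$$v(z,B)=\mathbb E[\phi_z;E_B].$$
We need two properties of $v$.

First,
$$v(z,B)=v(z,B\setminus\{z\})\qquad\text{whenever }B\setminus\{z\}\ne\varnothing.\tag{2.1}$$
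Only the case $z\in B$ needs proof. Then $E_B\subseteq E_{B\setminus\{z\}}$, and on the difference of these events $z$ lies outside the cluster containing $B\setminus\{z\}$. Reversing the sign on the cluster of $z$ preserves that difference and changes $\phi_z$ to $-\phi_z$. So the difference contributes zero.

Second,
$$v(\cdot,B)\ge0\qquad\text{and}\qquad Pv(\cdot,B)\le v(\cdot,B).\tag{2.2}$$
It suffices to show that $v(\cdot,B)=G\beta$ for some $\beta\ge0$. If $B=\{y\}$, then $v(z,B)=G(z,y)/(m_y\sigma_y\sqrt{2\pi})$, which has this form.

If $|B|\ge2$, then $F(\phi):=\mathbf P(E_B\mid\phi)$ is the probability that $B$ is connected in the percolation with parameters $1-\exp(-2w_{yz}\phi_y^+\phi_z^+)$. Thus $F$ is nondecreasing in each coordinate. It is also locally Lipschitz, with a gradient of at most linear growth. Gaussian integration by parts gives
$$v(z,B)=\sum_yG(z,y)\,m_y^{-1}\,\mathbb E[\partial_yF(\phi)],$$
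and (2.2) follows.

Now run the chain $(X_t)$ from $x$, and let $B_t=A\setminus\{X_0,\dots,X_{t-1}\}$. This set is nonempty for $t\le\tau_A$. For such $t$ put $M_t=v(X_t,B_t)$, with $M_t=0$ once the chain has been killed. If the chain is alive at time $t<\tau_A$, then $B_{t+1}=B_t\setminus\{X_t\}$ is nonempty, and (2.1) and (2.2) give
$$M_t=v(X_t,B_{t+1})\ge\mathbb E_x[M_{t+1}\mid X_0,\dots,X_t].$$
So $M_{t\wedge\tau_A}$ is a nonnegative supermartingale.

If $\tau_A<\infty$ and $X_{\tau_A}=y$, then $B_{\tau_A}=\{y\}$ and $M_{\tau_A}=\sigma_y/\sqrt{2\pi}$. Since $M_0=v(x,A)\le\mathbb E[\phi_x^+;\Omega]$, Fatou's lemma completes the proof. $\square$

PROOF OF LEMMA 2.2. The field $(\sqrt{m_y}\,\phi_y)$ has covariance $H=H_1+H_2$, where
$$H_1=\sum_{j<2k}Q^j,\qquad H_2=Q^{2k}H.$$
An eigenvalue $\theta$ of $Q$ gives the eigenvalue $(1-\theta^{2k})/(1-\theta)\in(0,2k]$ of $H_1$, and the eigenvalue $\theta^{2k}/(1-\theta)\ge0$ of $H_2$. We may therefore write the field as $\zeta+\eta$, with independent centered Gaussian summands of covariances $H_1$ and $H_2$. Note that $H_1(y,y)=g_k(y)\ge1$.

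Let $U(h)$ denote the second term of (1.9), regarded as a function on $\mathbb R^V$. We claim that for every $h\in\mathbb R^V$,
$$\mathbf P(\zeta_y+h_y>0\text{ for all }y\in A)\le e^{-U(h)}.\tag{2.3}$$
This is a case of the Gaussian Hölder inequality of [5], and we include the short proof.

Let $\zeta(t)$ be a Brownian motion with covariance $tH_1$. For $y\in A$ and $t<1$, set
$$u_y(t)=\Phi\Big(\frac{h_y+\zeta_y(t)}{\sqrt{g_k(y)(1-t)}}\Big).$$
This is a positive martingale, with $du_y=u_ya_y\,d\zeta_y$ for an adapted process $a_y$. Put $a_y=0$ off $A$. By Itô's formula, $Y=\prod_{y\in A}u_y^{1/(2k)}$ has drift
$$\frac{Y}{4k}\Big(\frac1{2k}\langle a,H_1a\rangle-\sum_{y\in A}g_k(y)a_y^2\Big)\le0.$$
So $Y$ is a bounded supermartingale starting from $e^{-U(h)}$. As $t\uparrow1$ it converges almost surely to the indicator of the event in (2.3), with $\zeta=\zeta(1)$. This proves the claim.

Conditioning on $\eta$, we obtain $\mathbf P(\Omega)\le\mathbb Ee^{-U(\eta)}$. The function $\frac12\langle h,H^{-1}h\rangle+U(h)$ is strictly convex and coercive on $\mathbb R^V$. It does not increase when $h$ is replaced by $|h|$, because $Q$ has nonnegative entries. Its minimum over $\mathbb R^V$ is therefore $\mathcal J$.

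Let $h^*$ be the minimizer and put $\mu=H^{-1}h^*=-\nabla U(h^*)$. By convexity, $U(\eta)\ge U(h^*)-\langle\mu,\eta-h^*\rangle$. Since $\langle\mu,H_2\mu\rangle\le\langle\mu,H\mu\rangle=\langle\mu,h^*\rangle$, we conclude that
$$\mathbb Ee^{-U(\eta)}\le\exp\Big(-U(h^*)-\langle\mu,h^*\rangle+\tfrac12\langle\mu,H_2\mu\rangle\Big)\le e^{-\mathcal J}.\qquad\square$$

## 3. Proof of Theorem 1.1.

We apply Theorem 1.4 with $A=V$ and $s=1-\lambda$. The operator norm of $H$ is $1/\lambda$, so we may always take $\Gamma=1/\lambda$. Also $1\le G(y,y)\le1/\lambda$ for every $y$, and by Markov's inequality,
$$\mathbf P_x(\tau_{\rm cov}\le T)\le e^{T\lambda/(1-\lambda)}\,\mathbb E_x[s^{\tau_{\rm cov}}].\tag{3.1}$$

For (1.2), take $k=g=1$ and
$$\lambda=\frac{e^{-C-6}}{2\sqrt C}\ge\frac{e^{-C}}{1000\sqrt C}.$$
If $\lambda<1/n$, the right side of (1.2) exceeds $1$. We may thus assume $\lambda\ge1/n$, so that $\kappa^2\le n/m_x$.

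Here $\log\rho=C+6+\frac12\log C\le8C$, whence
$$\log\rho-\tfrac12\log\log\rho-2\ge C+4-\tfrac12\log8\ge C+2.$$
By (1.11) we may take $J=n\lambda(C+2)$, which is at most $n$. Since $C/(1-\lambda)\le C+1$, combining (3.1) with (1.10) yields
$$\mathbf P_x(\tau_{\rm cov}\le Cn)\le e^{n\lambda(C+1)}\sqrt{n/m_x}\;5\sqrt n\;e^{-n\lambda(C+2)}=\frac{5n}{\sqrt{m_x}}\,e^{-n\lambda}.$$
This proves (1.2).

For the SRW on a connected simple graph we have $m_x\ge n^{-2}$. For a stationary start we use $\sum_x\sqrt{m_x}\le\sqrt n$. In both cases the prefactor in (1.2) becomes at most $5n^2$. With $C=\log n-\frac32\log\log n-9$ and $n$ large,
$$\frac{ne^{-C}}{1000\sqrt C}\ge\frac{e^9}{1000}\log n\ge8\log n,$$
and (1.3) follows.

Finally, the SRW on a $\Delta$-regular graph is the projection of the SRW on the $\Delta$-regular tree. Its return probabilities are therefore at least those of the tree, which sum to $g_*=(\Delta-1)/(\Delta-2)$. Take $\lambda=n^{-1+\varepsilon/4}$. For a suitable fixed $k$ and all large $n$, we may use $g=(1-\varepsilon/3)g_*$ in (1.11). This allows the choice
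$$J=(1-2\varepsilon/3)\,g_*\,n^{\varepsilon/4}\log n.$$
For $T=(1-\varepsilon)g_*n\log n$, the exponent in (3.1) is $(1-\varepsilon+o(1))g_*n^{\varepsilon/4}\log n$. As $\kappa^2\le n$, we obtain (1.4). $\square$

## 4. The upper bounds for Theorems 1.2 and 1.3.

The bounds (1.10) and (1.11) hold for the SRW on $\mathbb Z^d$, any finite $A$ and any starting point, with $\kappa=1$ and $H=G$. Here we require $s<1$ if $d=2$. To see this, apply them to the walk killed on leaving a finite set $\Lambda$, and let $\Lambda\uparrow\mathbb Z^d$. Killing only decreases the entries of $H$, it does not affect $g_k$ on $A$ once $\Lambda$ is large, and $\kappa\to1$.

Suppose first that $d\ge3$, and take $s=1$. Then $g_k\uparrow G(0,0)=1/\gamma_d$ as $k\to\infty$. By [12], Theorem 1.5.4,
$$G(0,y)\sim a_d|y|^{2-d},\qquad a_d=\frac2{(d-2)\omega_d}.\tag{4.1}$$

Fix $0<\alpha<\beta$ and consider the shell $K=D(0,\beta r)\setminus D(0,\alpha r)$. By Newton's theorem, the average of $|x-y|^{2-d}$ over the sphere $|y|=t$ equals $\max(t,|x|)^{2-d}$. The singularity is integrable, so Riemann sums give, uniformly in $x\in D(0,\beta r)$,
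$$(a_d-o(1))(\beta r)^{2-d}\le\frac1{|K|}\sum_{y\in K}G(x,y)\le(a_d+o(1))(\alpha r)^{2-d}.\tag{4.2}$$

A walk that covers $D(0,r)$ covers the shell $K$ with $\alpha=1-\varepsilon$ and $\beta=1$. For $A=K$ we may take $\Gamma=(a_d+o(1))(\alpha r)^{2-d}|K|$, which is of order $r^2$. For fixed $k$, (1.11) then gives
$$\mathcal J\ge(2-o(1))\,\frac{g_k}{a_d}\,(\alpha r)^{d-2}\log r.$$
Letting $k\to\infty$ and $\varepsilon\to0$, we get
$$\sup_x\mathbf P_x(\tau_{D(0,r)}<\infty)\le e^{-(1-o(1))I(r)},\qquad I(r):=\frac{2}{a_d\gamma_d}\,r^{d-2}\log r.\tag{4.3}$$
The function $I(r)$ is the right side of (1.5).

For $A=I_N\subset\mathbb Z^3$, since $a_3=3/(2\pi)$, we may take $\Gamma=(1+o(1))(3/\pi)\log N$. Then (1.11) gives
$$\mathcal J\ge(1-o(1))\,g_k\,\frac{\pi N\log\log N}{3\log N}.$$
Letting $k\to\infty$ yields the upper bound on the probability in (1.8).

Any nearest-neighbor path from the origin to $\ell^1$-distance $N$ contains points $y_0,\dots,y_N$ with $\|y_j\|_1=j$. These satisfy $|y_i-y_j|\ge|i-j|/\sqrt3$, so for this set we may take $\Gamma=C\log N$. Hence the path is covered with probability at most $\exp(-cN\log\log N/\log N)$.

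It remains to prove (1.7). Let $d=2$, $A=I_N$, $k=\lceil\sqrt N\rceil$ and $s=1-\lambda$, where $\lambda=b^2N^{-2}\log^4N$ and $b>0$ is a constant. Since $s^{2k}\to1$, we may take $g=c\log N$.

The second coordinate of the walk vanishes at time $j$ with probability at most $C/\sqrt{j+1}$. So we may take
$$\Gamma=C\lambda^{-1/2}=\frac{CN}{b\log^2N}.$$
Then $\rho=N^{1/2+o(1)}$, and (1.11) gives $\mathcal J\ge c_0b\log^4N$ for large $N$, with $c_0>0$ independent of $b$. As in (3.1),
$$\mathbf P(\tau_{I_N}\le N^2)\le\exp\big((2b^2-c_0b+o(1))\log^4N\big).$$
The choice $b=c_0/4$ proves (1.7). $\square$

## 5. The lower bounds for Theorems 1.2 and 1.3.

Let $d\ge3$ and $\Lambda=D(0,r^2)$, where $r=N$ in the case of the segment. Write $T$ for the exit time of $\Lambda$, and $G_\Lambda$ for the Green function of the walk killed at time $T$. By (4.1), uniformly in $x,y\in D(0,2r)$,
$$G_\Lambda(x,y)=(1+o(1))\,G(x,y),\qquad\mathbf P_x(\tau_{\{y\}}<T)\ge c\,(1+|x-y|)^{2-d}.\tag{5.1}$$

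Our strategy is to follow a tilted walk until few sites remain, and then to visit those one at a time. Let $A,K\subseteq D(0,2r)$ be nonempty, with $0\in A$. Let $\mu$ be a function that is positive on $K$ and zero elsewhere, and define
$$h=G_\Lambda\mu,\qquad W=\mu/h,\qquad\mathcal E=\sum_y\mu_yh_y.$$
We regard $W$ also as a diagonal matrix, and put $u_j(z)=((G_\Lambda W)^jG_\Lambda)(z,z)$. For $U\subseteq A$ let
$$q(U)=\min_{x\in A\cup K}\mathbf P_x(\tau_U<T),\qquad p=\min_{x,y\in A\cup K}\mathbf P_x(\tau_{\{y\}}<T),$$
with $q(\varnothing)=1$. The next lemma is proved at the end of the section.

LEMMA 5.1. *For each $0<\delta<1$ there is a random set $U\subseteq A$ such that*
$$-\log\mathbf P_0(\tau_A<T)\le\mathcal E\big(1+2\delta\log(1/p)\big)+\mathbb E\log(1/q(U)),\tag{5.2}$$
*and for every $z\in A$,*
$$\mathbf P(z\in U)\le\exp\Big(-\frac{h_z^2}{\gamma_d^{-1}+2u_1(z)+u_3(z)/\delta}\Big).\tag{5.3}$$

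We use the lemma with $\delta=(\log r)^{-2}$, so that $\delta\log(1/p)\to0$ by (5.1). Fix $0<\varepsilon<1/2$.

For the ball, take $A=D(0,r)$ and $K=D(0,(1+\varepsilon)r)\setminus A$. Let $\mu$ be constant on $K$, normalized so that
$$\min_{A\cup K}h^2=2(1+\varepsilon)\gamma_d^{-1}\log r.$$
By (4.2) and (5.1), we have $\mathcal E\le(1+o(1))(1+\varepsilon)^{2d-3}I(r)$ and $W\le Cr^{-2}$. Hence, for $z\in A$,
$$u_1(z)\le Cr^{-2}\sum_{|y|\le3r}G(0,y)^2\le C/r.$$
The proof of the lemma shows that $u_3\le u_1$. So (5.3) gives $\mathbb E|U|\le r^{d-2-2\varepsilon+o(1)}$. Since $q(U)\ge p^{|U|}$, the last term of (5.2) is $o(I(r))$. Letting $\varepsilon\to0$, we obtain
$$\mathbf P_0(\tau_{D(0,r)}<T)\ge e^{-(1+o(1))I(r)}.\tag{5.4}$$
Together with (4.3), this proves (1.5).

For the segment in $\mathbb Z^3$, take $A=I_N$ and $K=\{je_1:-\varepsilon N\le j\le(1+\varepsilon)N\}$. Put $L=(3/\pi)\log N$. The function $G_\Lambda\mathbf 1_K$ equals $(1+o(1))L$ on $A$. On $K$ it lies between $(\frac12-o(1))L$ and $(1+o(1))L$. Let $\mu$ be constant on $K$, normalized so that
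$$\min_Ah^2=(1+\varepsilon)\gamma_3^{-1}\log\log N.$$
Then
$$\mathcal E\le(1+o(1))(1+\varepsilon)(1+2\varepsilon)\,\frac{N\log\log N}{\gamma_3L},\qquad W\le\frac C{\log N}.$$

The sequence $f(j)=G(0,je_1)$ belongs to $\ell^{4/3}(\mathbb Z)$. By Young's inequality, its fourfold convolution is bounded. Thus, for $z\in A$,
$$u_1(z)\le\frac{C\|f\|_2^2}{\log N},\qquad u_3(z)\le\frac{C\|f\|_{4/3}^4}{\log^3N}.$$
It follows from (5.3) that $\mathbb E|U|\le N(\log N)^{-1-\varepsilon/2}$ for large $N$.

Now visit the points of $U$ from left to right. The gaps between them sum to at most $N$, so (5.1) and the concavity of the logarithm give
$$\log(1/q(U))\le C\log N+|U|\log(CN/|U|).$$
For $C$ large, $t\mapsto t\log(CN/t)$ is concave and increasing on $[0,N+1]$. The last term of (5.2) is therefore $o(N/\log N)$. Letting $\varepsilon\to0$ completes the proof of (1.8).

PROOF OF LEMMA 5.1. We run the walk $X$ in continuous time at rate one, killed on leaving $\Lambda$. This changes neither its range nor its Green function. Expanding the exponential shows that
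$$G^\delta(x,y):=\mathbb E_x\int_0^Te^{(1-\delta)\int_0^tW(X_u)\,du}\,\mathbf 1_{\{X_t=y\}}\,dt=\sum_{j\ge0}(1-\delta)^j\big((G_\Lambda W)^jG_\Lambda\big)(x,y).$$
This kernel is symmetric. Since $G_\Lambda Wh=h$, we have
$$\delta\,G^\delta\mu=h.\tag{5.5}$$

The matrix $R=W^{1/2}G_\Lambda W^{1/2}$ on $K$ is positive semidefinite and has nonnegative entries. It has the positive eigenvector $W^{1/2}h$ with eigenvalue $1$, so its norm is $1$. For $j\ge1$ we have $u_j(z)=\langle f_z,R^{j-1}f_z\rangle$, where $f_z=W^{1/2}G_\Lambda(\cdot,z)$. Hence $u_j(z)$ is nonincreasing in $j\ge1$, and
$$G^\delta(z,z)\le\gamma_d^{-1}+2u_1(z)+u_3(z)/\delta.\tag{5.6}$$

Stop the walk at the first ring of a clock that runs at rate $\delta W(X_t)$. Let $\mathsf P_x$ be the subprobability law of the stopped path started at $x$, restricted to the event that the clock rings before $T$. Such a path $\xi$ ends at a point $e(\xi)\in K$. Write $W(\xi)$ for the time integral of $W$ along it, and define
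$$\mathsf Q_x(d\xi)=\frac{h(e(\xi))}{h(x)}\,e^{W(\xi)}\,\mathsf P_x(d\xi).$$
The total mass of $\mathsf Q_x$ is $\delta G^\delta\mu(x)/h(x)$, which equals $1$ by (5.5).

By the Markov property and (5.5), the mean time spent at $z$ under $\mathsf Q_x$ is $G^\delta(x,z)h_z/h_x$. The density defining $\mathsf Q_x$ is multiplicative, so after hitting $z$ the path continues with law $\mathsf Q_z$. Dividing by the mean time at $z$ under $\mathsf Q_z$, we find that
$$\mathsf Q_x(\xi\text{ hits }z)=\frac{G^\delta(x,z)\,h_z}{h_x\,G^\delta(z,z)}.$$

Let $\xi_1,\dots,\xi_M$ be a Poisson collection of paths, listed in uniformly random order, with intensity $\nu=\sum_{x\in K}\delta\mu_xh_x\mathsf Q_x$. Let $U$ be the set of points of $A$ that none of them visits. Then $\mathbb EM=\delta\mathcal E$. By (5.5), the expected total time these paths spend at $z$ is $h_z^2$, and
$$\nu(\xi\text{ hits }z)=h_z^2/G^\delta(z,z).$$
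With (5.6), the last identity gives (5.3). We also have $\mathbb E\sum_iW(\xi_i)=\sum_zW_zh_z^2=\mathcal E$.

Condition on $M$ and on the starting points $x_1,\dots,x_M$ of these paths. One way for the original walk to cover $A$ is as follows. It hits $x_1$, runs until the clock rings, hits $x_2$, runs until a new clock rings, and so on. Finally it visits the points of $A$ missed by these $M$ pieces. By the strong Markov property,
$$\mathbf P_0(\tau_A<T)\ge p^M\int q(U)\prod_{i=1}^M\mathsf P_{x_i}(d\xi_i).$$
As $h$ is superharmonic for the killed walk, $h(x)\ge p\,h(y)$ for $x,y\in K$. Hence $\mathsf P_x\ge p\,e^{-W(\xi)}\mathsf Q_x$. Averaging over $M$ and the $x_i$, we arrive at
$$\mathbf P_0(\tau_A<T)\ge\mathbb E\Big[p^{2M}\,e^{-\sum_iW(\xi_i)}\,q(U)\Big].$$
Jensen's inequality now gives (5.2). $\square$

## 6. The largest covered ball.

Let $r_n$ denote the right side of (1.6). For each fixed $a>0$,
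$$I(ar_n)\sim a^{d-2}\log n.\tag{6.1}$$
Moving the center of a ball to the nearest lattice point costs $O(1)$ in its radius, so we need only consider lattice centers.

Let $a>1$ and $r=ar_n$. Suppose that a ball of radius $r$ is covered by time $n$, and consider the first time $i\le n$ at which the walk enters it. The center is then within distance $r$ of the walk, and the ball is covered by the walk from time $i$ on. By the Markov property, (4.3) and (6.1), this event has probability at most
$$(n+1)\,|D(0,r)|\,e^{-(1-o(1))I(r)}=n^{1-a^{d-2}+o(1)}.$$
This is summable along $n=2^j$. Since $\widetilde{\mathcal R}(n)$ is nondecreasing and $r_{2n}\sim r_n$, the Borel–Cantelli lemma gives $\limsup\widetilde{\mathcal R}(n)/r_n\le1$ almost surely.

Now let $a<1$, $r=ar_n$ and $t=\lceil r^{d+4}\rceil$. In each block of $\lceil r^4\rceil$ steps the walk leaves $D(0,r^2)$ with probability bounded away from zero. So $\mathbf P_0(T>t)\le Ce^{-cr^d}$, which is negligible compared with the right side of (5.4). Therefore
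$$\mathbf P_0(\tau_{D(0,r)}\le t)\ge n^{-a^{d-2}+o(1)}.$$
Divide the first $n$ steps into $\lfloor n/t\rfloor=n^{1-o(1)}$ blocks of length $t$. The events that a block covers the ball of radius $r$ about its own starting point are independent. Hence
$$\mathbf P\big(\widetilde{\mathcal R}(n)<ar_n\big)\le\exp\big(-n^{1-a^{d-2}+o(1)}\big).$$
This is summable in $n$, so $\liminf\widetilde{\mathcal R}(n)/r_n\ge1$ almost surely, and (1.6) follows. $\square$

## REFERENCES

[1] ALDOUS, D. J. (1989). Lower bounds for covering times for reversible Markov chains and random walks on graphs. *J. Theoret. Probab.* **2** 91–100.

[2] ALDOUS, D. and FILL, J. A. (2002). *Reversible Markov Chains and Random Walks on Graphs*. Unfinished monograph.

[3] BENJAMINI, I., GUREL-GUREVICH, O. and MORRIS, B. (2013). Linear cover time is exponentially unlikely. *Probab. Theory Related Fields* **155** 451–461.

[4] BOLTHAUSEN, E., DEUSCHEL, J.-D. and ZEITOUNI, O. (1995). Entropic repulsion of the lattice free field. *Comm. Math. Phys.* **170** 417–443.

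[5] CHEN, W.-K., DAFNIS, N. and PAOURIS, G. (2015). Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.* **280** 643–689.

[6] COOPER, C. and FRIEZE, A. (2005). The cover time of random regular graphs. *SIAM J. Discrete Math.* **18** 728–740.

[7] DEMBO, A., PERES, Y. and ROSEN, J. (2007). How large a disc is covered by a random walk in $n$ steps? *Ann. Probab.* **35** 577–601.

[8] DING, J., LEE, J. R. and PERES, Y. (2012). Cover times, blanket times, and majorizing measures. *Ann. of Math.* **175** 1409–1471.

[9] DUBROFF, Q. and KAHN, J. (2025). Linear cover time is exponentially unlikely. *Ann. Probab.* **53**.

[10] ERDŐS, P. and RÉVÉSZ, P. (1991). Three problems on the random walk in $\mathbb Z^d$. *Studia Sci. Math. Hungar.* **26** 309–320.

[11] FEIGE, U. (1995). A tight lower bound on the cover time for random walks on graphs. *Random Structures Algorithms* **6** 433–438.

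[12] LAWLER, G. F. (1991). *Intersections of Random Walks*. Birkhäuser, Boston.

[13] LI, X. (2017). A lower bound for disconnection by simple random walk. *Ann. Probab.* **45** 879–931.

[14] LUPU, T. (2016). From loop clusters and random interlacements to the free field. *Ann. Probab.* **44** 2117–2146.

[15] PEMANTLE, R. (1997). The probability that Brownian motion almost contains a line. *Ann. Inst. H. Poincaré Probab. Statist.* **33** 147–165.

[16] PROCACCIA, E. B. and ZHANG, Y. (2018). On covering paths with 3 dimensional random walk. *Electron. Commun. Probab.* **23**.

[17] ZHAI, A. (2018). Exponential concentration of cover times. *Electron. J. Probab.* **23**.
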